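\documentclass[12pt]{amsart}
\usepackage{amscd,amsmath,amssymb,amsfonts}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\numberwithin{thm}{section}
\numberwithin{equation}{section}

\newcommand{\Hom}{{\rm Hom}}
\newcommand{\End}{{\rm End}}
\newcommand{\Lie}{{\rm Lie}}
\newcommand{\Sym}{{\rm Sym}}
\newcommand{\sI}{{\mathcal I}}
\newcommand{\sO}{{\mathcal O}}
\newcommand{\sP}{{\mathcal P}}
\newcommand{\F}{{\mathbb F}}
\renewcommand{\P}{{\mathbb P}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Qbar}{{\overline{\mathbb Q}}_\ell}
\newcommand{\fg}{{\mathfrak g}}
\newcommand{\fh}{{\mathfrak h}}
\newcommand{\fs}{{\mathfrak s}}
\newcommand{\fu}{{\mathfrak u}}
\newcommand{\bH}{{\mathbf H}}

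\begin{document}

\title[Cubic Threefolds over $\overline{\F}_p$]{Decomposition of the Diagonal for Cubic Threefolds over $\overline{\F}_p$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
Every smooth cubic threefold over $\overline{\F}_p$, $p$ odd, is shown to have universally trivial $CH_0$. This was previously known under the Tate conjecture for surfaces. We deduce it from the integral Tate conjecture for one-cycles on abelian varieties over $\overline{\F}_p$, which we prove at every prime $\ell\neq p$, including $\ell=2$.
\end{abstract}
\maketitle

\section{Introduction}

Let $X$ be a smooth cubic threefold over an algebraically closed field $k$. A decomposition of the diagonal of $X$ is an identity
\begin{equation}\label{dec}
\Delta_X=X\times x+Z\quad\text{in } CH^3(X\times X),
\end{equation}
where $x\in X(k)$ and $Z$ does not dominate the first factor. It exists if and only if $CH_0(X_L)=\Z$ for all fields $L\supset k$, and this is a necessary condition for stable rationality. Over the complex numbers, Voisin \cite{V1} showed that \eqref{dec} exists exactly when the minimal class $\theta^4/4!$ of the intermediate Jacobian is algebraic. This happens for certain special cubics \cite{V1}, \cite{CT}, but Engel, de Gaay Fortman and Schreieder \cite{EGS} proved that it fails for the very general one. Mboro \cite{Mb} extended Voisin's criterion to odd characteristic. He observed that the Tate conjecture for all surfaces over finite fields would force the opposite behaviour over $\overline{\F}_p$. Our main result, Theorem \ref{thm:cubic}, confirms his prediction unconditionally: \emph{for $p$ odd, every smooth cubic threefold over $\overline{\F}_p$ has a decomposition of the diagonal.}

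We obtain this from the case $\ell=2$ of Theorem \ref{thm:tate}: \emph{on an abelian variety of dimension $g$ over $\overline{\F}_p$, every Tate class in $H^{2g-2}(\Z_\ell(g-1))$, $\ell\ne p$, is a $\Z_\ell$-linear combination of classes of curves.} With $\Q_\ell$-coefficients this follows from \cite{Ta}. Schoen \cite{Sc} proved the integral statement for all smooth projective varieties, assuming the Tate conjecture for surfaces. Without that assumption it was known for abelian threefolds \cite{To}, and for products of Jacobians and their direct summands \cite{BG}, \cite{SS}. (For separably rationally connected varieties in place of abelian varieties, see \cite{TX}.) One consequence is that on any abelian variety over $\overline{\F}_p$, multiplication by some power of $p$ factors through a product of Jacobians. Scavia and Suzuki \cite[Corollary 1.6]{SS} had derived this from the Tate conjecture.

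Schoen lifts a given class to a surface moving in a pencil. He then uses monodromy and the Chebotarev theorem to find a member of the pencil on which some lift is a Tate class. We keep this plan, but we carry it out with surfaces dominated by the square of a curve, where Tate's theorem applies. The square of a moving curve will not do. Its homology contains the tensor product of the fixed and the moving parts of $H_1$, and a component there cannot be made Tate by a density argument. We therefore take curves stable under a group of translations and divide their squares by that group, which removes the unwanted component of a well chosen lift. For $\ell=2$ we also divide by the exchange of the factors. This carries the result across an isogeny with kernel killed by $\ell$, and every abelian variety is reached by induction from a Jacobian.

Section \ref{sec:mon} contains the monodromy computation, section \ref{sec:curves} the construction of the cycles, and section \ref{sec:cubic} the application to cubics. The method does not treat $\ell=p$, so cubics in characteristic $2$ are left open. It also gives no control on the finite field over which the cycles are defined.

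\section{Prym monodromy}\label{sec:mon}

From now on $k=\overline{\F}_p$ and $\ell\neq p$ is a prime. For $Y$ smooth and projective over $k$ we put
\[
H_1(Y)=\Hom(H^1(Y,\Z_\ell),\Z_\ell),\qquad H_2(Y)=\Hom(H^2(Y,\Z_\ell(1)),\Z_\ell).
\]
These are free $\Z_\ell$-modules, covariant in $Y$. An element of $H_2(Y)$ is \emph{algebraic} if it is a $\Z_\ell$-linear combination of classes of curves. An element of $H_2(Y)\otimes\Q_\ell$ is a \emph{Tate class} if it is fixed by the Galois group of some finite field of definition of $Y$. If $Y$ is an abelian variety of dimension $g$, then $H_1(Y)$ is the Tate module, and the Pontryagin product and Poincar\'e duality give
\begin{equation}\label{H2}
\textstyle(\bigwedge^2H_1(Y))(-1)=H_2(Y)=H^{2g-2}(Y,\Z_\ell(g-1)).
\end{equation}
A class in $H_2(Y)$ is then an alternating form on $H^1(Y,\Z_\ell)$. We call it \emph{unimodular} if this form is perfect. The condition depends only on the class modulo $\ell$.

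In this section we fix an isogeny of abelian varieties
\begin{equation}\label{isog}
0\to G\to Y'\xrightarrow{\ \varphi\ }Y\to 0 .
\end{equation}
We assume that $G$ is nonzero and killed by $\ell$, that $\dim Y\geq2$, and that $H_2(Y)$ contains an algebraic unimodular class.

\begin{lem}\label{lem:surface}
There are a smooth connected projective surface $W\subset\P^N$ and a morphism $W\to Y$ with the following properties.
\begin{itemize}
\item[(i)] The surface $W'=W\times_YY'$ is connected, and $G$ acts trivially on $H^i(W',\Q_\ell)$ for $i\neq2$.
\item[(ii)] The class in $H_2(Y)$ of a hyperplane section of $W$ is unimodular.
\item[(iii)] $W$ has a Lefschetz pencil of hyperplane sections.
\end{itemize}
\end{lem}
\begin{proof}
Changing coefficients modulo $\ell$, we find an effective one-cycle on $Y$ with unimodular class. It is the direct image of a smooth projective curve $D$, possibly disconnected. Embed $D$ in some $\P^r$, and hence in $Y\times\P^r$. A smooth curve in a smooth projective variety of dimension $\geq3$ lies on a smooth hypersurface section of large degree \cite{AK}. Repeated use of this gives a smooth complete intersection surface $W\subset Y\times\P^r$ containing $D$.

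The surface $W'$ is obtained from $Y'\times\P^r$ by taking successive smooth ample divisors. By the weak Lefschetz theorem it is connected and $H^1(W',\Q_\ell)=H^1(Y',\Q_\ell)$. Translations act trivially on the latter group, so (i) follows by Poincar\'e duality.

For large $n$ the bundle $\sO_W(D)\otimes\sO_W(\ell n)$ is very ample. Compose the resulting embedding with the Veronese embedding of degree $\ell+1$. A hyperplane section is congruent to $D$ modulo $\ell$, whence (ii). Property (iii) holds after any Veronese embedding of degree $\geq2$, by \cite[XVII, 2.5]{SGA}.
\end{proof}

Let $U\subset(\P^N)^\vee$ be the open set of hyperplanes transverse to $W$. For $t\in U(k)$ let $C_t\subset W$ be the hyperplane section and $C'_t\subset W'$ its inverse image. We have a cartesian square
\begin{equation}\label{square}
\begin{CD}
C'_t @>f'>> Y'\\
@V\pi VV @VV\varphi V\\
C_t @>f>> Y.
\end{CD}
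\end{equation}
The curve $C'_t$ is connected, being ample on $W'$. By (ii), $f^*$ is injective on $H^1$, so $C_t$ has genus $h\geq\dim Y\geq2$.

Let $k_0$ be any finite field over which all these objects and the points of $G$ are defined, and let $U_0$ be the model of $U$. Fix $o\in U(k)$ and write $C=C_o$, $C'=C'_o$,
\[
\Pi=\pi_1(U_0,o),\qquad \Pi^g=\pi_1(U,o).
\]
A point $t\in U(k)$ and a path in $U$ from $o$ to $t$ determine an element of $\Pi$, namely the Frobenius of the field $k_0(t)$. We call these the \emph{Frobenius elements}. They are dense in $\Pi$ by the Chebotarev theorem \cite{Se}.

The group $\Pi$ acts on $H_1(C)$ and $H_1(C')$. It acts on $H_1(Y)$ and $H_1(Y')$ through ${\rm Gal}(k/k_0)$, and the maps induced by \eqref{square} are equivariant. The actions of $\Pi$ and $G$ commute, so there is a $\Pi$-stable decomposition
\begin{equation}\label{VP}
V:=H_1(C')\otimes\Q_\ell=V^G\oplus P,\qquad P\otimes\Qbar=\bigoplus_{\chi\neq1}P_\chi ,
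\end{equation}
where $\chi$ runs through the nontrivial characters of $G$. Since $G$ acts freely on $C'$, the Lefschetz formula gives $\dim P_\chi=2h-2$. The intersection form restricts to a $\Pi$-equivariant symplectic form $\langle\ ,\ \rangle:P\times P\to\Q_\ell(1)$, under which $P_\chi$ is dual to $P_{\chi^{-1}}$.

The next lemma is proved by the method of moments, as in \cite{K2}.

\begin{lem}\label{lem:irr}
The $\Pi^g$-modules $P_\chi$, $\chi\neq1$, are irreducible and pairwise non-isomorphic.
\end{lem}
\begin{proof}
Let $\sP$ be the lisse sheaf on $U_0$ whose stalk at $t$ is the $G$-stable complement of the invariants in $H^1(C'_t,\Q_\ell)$. It is pure of weight $1$ and corresponds to $P(-1)$. By \cite[3.4.1]{De}, $P$ is a semisimple $\Pi^g$-module. There are $|G|-1$ summands $P_\chi$, all nonzero, so it suffices to show
\begin{equation}\label{dbound}
d:=\dim\End_{\Pi^g}(P)\leq|G|-1 .
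\end{equation}

Let $\F_q$ be a variable finite extension of $k_0$. For $x\in W(\F_q)$ let $\nu(x)+1$ be the number of points of $W'(\F_q)$ above $x$. This number is $0$ or $|G|$, so $\nu^2=(|G|-2)\nu+|G|-1$. By Lemma \ref{lem:surface}(i) and the Weil bounds,
\[
\sum_x\nu(x)=O(q),\qquad\sum_x\nu(x)^2=(|G|-1)q^2+O(q^{3/2}).
\]
For a linear form $u\in\F_q^{N+1}$ let $a(u)$ be the sum of the $\nu(x)$ with $u(x)=0$. There are $q^N$ forms vanishing at a given point, and $q^{N-1}$ vanishing at two distinct points. Hence
\begin{align*}
\sum_ua(u)^2&\leq q^{N-1}\Big(\sum_x\nu(x)\Big)^2+q^N\sum_x\nu(x)^2\\
&=(|G|-1)q^{N+2}+O(q^{N+3/2}).
\end{align*}
Each $t\in U(\F_q)$ is defined by $q-1$ forms $u$. For these, $a(u)=\#C'_t(\F_q)-\#C_t(\F_q)$ is minus the trace of the geometric Frobenius $F_t$ on $\sP$. Therefore
\begin{equation}\label{moment}
\sum_{t\in U(\F_q)}{\rm Tr}(F_t\,|\,\sP\otimes\sP)\leq(|G|-1)q^{N+1}+O(q^{N+1/2}).
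\end{equation}
By the trace formula and \cite[3.3.1]{De}, the left side differs by $O(q^{N+1/2})$ from the trace of Frobenius on
\[
H^{2N}_c(U,\sP\otimes\sP)=(P\otimes P)_{\Pi^g}(-N-2).
\]
This space has dimension $d$, because $P$ is self-dual under $\Pi^g$. For $q=|k_0|^n$ the eigenvalues on it are $q^{N+1}\alpha_i^n$, $1\le i\le d$, with $|\alpha_i|=1$. There are arbitrarily large $n$ for which all the $\alpha_i^n$ are as close to $1$ as we please. Thus \eqref{moment} implies \eqref{dbound}.
\end{proof}

Write $\dagger$ for the adjoint with respect to $\langle\ ,\ \rangle$, and put
\begin{gather*}
\fu=\{\xi\in\End_G(P)\ |\ \xi^\dagger=-\xi\},\qquad \fg=[\fu,\fu],\\
\fs=\{\psi\in\End_G(P)\ |\ \psi^\dagger=\psi\}.
\end{gather*}
For $\ell=2$ we have $\fg\otimes\Qbar=\prod_{\chi\ne1}\mathfrak{sp}(P_\chi)$. For $\ell$ odd we have $\fg\otimes\Qbar=\prod\mathfrak{sl}(P_\chi)$, with one factor for each pair $\{\chi,\chi^{-1}\}$ of nontrivial characters.

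\begin{lem}\label{lem:big}
The image of $\Pi^g$ in $GL(P)$ is an $\ell$-adic Lie group with Lie algebra $\fg$.
\end{lem}
\begin{proof}
The complement of $U$ is the dual variety of $W$, which is irreducible. Projective space is simply connected and $\Pi^g\neq1$ by Lemma \ref{lem:irr}. By purity of the branch locus, the dual variety is therefore a hypersurface, and $\Pi^g$ is topologically generated by the conjugates of the inertia group $I$ at its generic point.

By Lemma \ref{lem:surface}(iii), the hyperplane section at that point has a single singularity, which is a node. Its inverse image in $W'$ has $|G|$ nodes, permuted transitively by $G$. The vanishing cycles at these nodes are mutually orthogonal, and up to sign they form one $G$-orbit. By the Picard--Lefschetz formula \cite[XV, 3.4]{SGA}, every $\sigma\in I$ satisfies $(\sigma-1)^2=0$ on $V$, and $(\sigma-1)V$ lies in the cyclic $\Q_\ell[G]$-module spanned by the vanishing cycles. In particular $\sigma-1$ has rank $\leq1$ on each $P_\chi$.

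Let $\bH$ be the Zariski closure of the image of $\Pi^g$ in $GL(P\otimes\Qbar)$. It is reductive by Lemma \ref{lem:irr} and generated by unipotent elements, so it is connected and semisimple. Its image in $GL(P_\chi)$ is irreducible and contains a unipotent pseudoreflection. A connected semisimple irreducible linear group containing such an element is the special linear group or a symplectic group \cite[Theorem 1.4]{K1}. If $\ell=2$, then $\bH$ preserves a symplectic form on $P_\chi$ and we get $Sp(P_\chi)$. If $\ell$ is odd, then $P_\chi$ is not self-dual by Lemma \ref{lem:irr} and we get $SL(P_\chi)$.

Thus $\Lie\,\bH\subset\fg\otimes\Qbar$ maps onto each simple factor. Suppose that the factors indexed by $\chi$ and $\chi'$ came from the same simple ideal of $\Lie\,\bH$. The only irreducible representations of dimension $n$ of $\mathfrak{sl}_n$ or $\mathfrak{sp}_n$ are the standard one and its dual. As $\bH$ is connected, $P_{\chi'}$ would be isomorphic to $P_\chi$ or $P_{\chi^{-1}}$ under $\Pi^g$, so $\chi'=\chi^{\pm1}$. Hence $\Lie\,\bH=\fg\otimes\Qbar$.

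Finally let $\fh\subset\fg$ be the Lie algebra of the image of $\Pi^g$. It is normalized by $\Pi^g$, so it is an ideal. The compact group $\Pi^g$ then acts on $\fg/\fh$ through a finite quotient, and the connected group $\bH$ acts trivially. Since $\fg$ is semisimple, $\fh=\fg$.
\end{proof}

\begin{lem}\label{lem:poly}
The elements of $\fs$ which can be written $Q(\xi)$, with $\xi\in\fg$ and $Q$ a polynomial with coefficients in $\Q_\ell[G]$, are dense in $\fs$.
\end{lem}
\begin{proof}
Suppose $\ell$ is odd. The image $R$ of $\Q_\ell[G]$ in $\End(P)$ is a product of copies of $\Q_\ell(\zeta_\ell)$, on each of which $\dagger$ inverts $\zeta_\ell$. So $R$ contains a unit $c$ with $c^\dagger=-c$. For any $\psi\in\fs$ we have $c\psi\in\fu=\fg\oplus(\fu\cap R)$, and the claim follows.

Suppose $\ell=2$. The $P_\chi$ are then defined over $\Q_2$, mutually orthogonal, and cut out by idempotents of $\Q_2[G]$. We may treat them one at a time. So let $\psi$ be self-adjoint on a symplectic $\Q_2$-space $P_\chi$ of dimension $2m$. Its characteristic polynomial is the square of a Pfaffian. For $\psi$ in a nonempty Zariski open set, which is dense for the $2$-adic topology, the Pfaffian has $m$ distinct roots $\alpha_i$. The generalized eigenspaces are then symplectic planes, and $\psi$ is scalar on each of them since it is self-adjoint. Thus $E=\Q_2[\psi]$ is \'etale of degree $m$, and $P_\chi=Ev\oplus Ev'$ is free of rank $2$ over $E$.

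Both summands are isotropic, since for $a,b\in E$ we have
\[
\langle av,bv\rangle=\langle bv,av\rangle=-\langle av,bv\rangle .
\]
Choose $c\in\Q_2$ so that the $(\alpha_i+c)^2$ are distinct. Let $\xi$ act as $\psi+c$ on $Ev$ and as $-(\psi+c)$ on $Ev'$. Then $\xi^\dagger=-\xi$, and $\xi^2=(\psi+c)^2$ generates $E$. Hence $\psi\in\Q_2[\xi]$.
\end{proof}

We call a tensor \emph{skew} if it is fixed by $a\otimes b\mapsto-b\otimes a$. Let
\begin{equation}\label{M}
M\subset(P\otimes P)(-1)
\end{equation}
be the $\Pi$-module of skew tensors invariant under the diagonal action of $G$.

\begin{prop}\label{prop:dense}
The elements of $M$ which are fixed by some Frobenius element are dense in $M$.
\end{prop}
\begin{proof}
Sending $a\otimes b$ to $\langle b,\cdot\,\rangle a$ identifies $M$ with $\fs$, on which $\Pi$ acts by conjugation. By Lemma \ref{lem:poly} it is enough to approximate an element $\psi=Q(\xi)$ of $\fs$, with $\xi\in\fg$. For large $n$, $\exp(\ell^n\xi)$ lies in the image of $\Pi^g$ by Lemma \ref{lem:big}. Frobenius elements are dense, so one of them acts on $P$ by an operator
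\[
F_n=\exp(\ell^n\xi)+O(\ell^{2n}).
\]
Then $\psi_n=Q(\ell^{-n}(F_n-1))$ is $G$-linear, commutes with $F_n$, and tends to $\psi$. Since $F_n$ is a symplectic similitude, it also commutes with $\psi_n^\dagger$. So $\frac12(\psi_n+\psi_n^\dagger)\in\fs$ is fixed by $F_n$ and tends to $\psi$.
\end{proof}

\section{Curve classes}\label{sec:curves}

We now turn the tensors of Proposition \ref{prop:dense} into curves. As in \cite{Sc}, integrality comes from the following property of divisors.

\begin{lem}\label{lem:sat}
Let $S$ be a smooth projective surface and $z\in H_2(S)$. If $\ell^nz$ is algebraic for some $n$, then $z$ is algebraic.
\end{lem}
\begin{proof}
By Poincar\'e duality $H_2(S)$ is $H^2(S,\Z_\ell(1))$ modulo torsion. By the Kummer sequence, the cokernel of $NS(S)\otimes\Z_\ell\to H^2(S,\Z_\ell(1))$ is the Tate module of ${\rm Br}(S)$, which is torsion free.
\end{proof}

We keep the notation and assumptions of section \ref{sec:mon} up to the end of Remark \ref{rmk:two}.

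\begin{lem}\label{lem:section}
There is a $\Z_\ell$-linear map $s:H_1(Y')\to H_1(C')$ with $f'_*s={\rm id}$ whose component $\bar s:H_1(Y')\to V^G$ in \eqref{VP} is $\Pi$-equivariant.
\end{lem}
\begin{proof}
Let $f^!:H^1(Y,\Z_\ell(1))\to H_1(C)$ be pullback followed by Poincar\'e duality. By Lemma \ref{lem:surface}(ii), $f_*f^!$ is an isomorphism. Thus $s_0=f^!(f_*f^!)^{-1}$ is a $\Pi$-equivariant section of $f_*:H_1(C)\to H_1(Y)$.

The covering $\pi$ is pulled back from $\varphi$, so $\pi_*H_1(C')$ is the kernel of
\[
H_1(C)\xrightarrow{f_*}H_1(Y)\to H_1(Y)/\varphi_*H_1(Y')=G .
\]
This kernel contains the image of $s_0\varphi_*$. As $H_1(Y')$ is free, we can choose $s$ with $\pi_*s=s_0\varphi_*$. Then $\varphi_*f'_*s=f_*\pi_*s=\varphi_*$, so $f'_*s={\rm id}$. The map $\pi_*$ kills $P$ and identifies $V^G$ with $H_1(C)\otimes\Q_\ell$. Under this identification $\bar s=s_0\varphi_*$, which is equivariant.
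\end{proof}

For $t\in U(k)$ let $G$ act diagonally on $C'_t\times C'_t$, and let $\tau$ exchange the factors. Put
\[
(\Gamma,\epsilon)=\begin{cases}(G,\,-1)&\text{if $\ell$ is odd,}\\ (G\times\langle\tau\rangle,\,+1)&\text{if }\ell=2.\end{cases}
\]
The morphism $m(x,y)=f'(x)+\epsilon f'(y)$ is $\Gamma$-invariant; for $\ell=2$ this uses $2G=0$. So it factors as
\begin{equation}\label{St}
m:\ C'_t\times C'_t\xrightarrow{\ \rho\ }S_t:=(C'_t\times C'_t)/\Gamma\longrightarrow Y'.
\end{equation}
The projective surface $S_t$ is smooth. Indeed $G$ acts freely, and for $\ell=2$ a nontrivial stabilizer is generated by a single involution $g\tau$. The automorphism $(1,g)$ conjugates $g\tau$ to $\tau$, so $S_t$ is \'etale locally the symmetric square of a smooth curve.

\begin{prop}\label{prop:step}
For an isogeny $Y'\to Y$ as in \eqref{isog}, every Tate class $\lambda\in H_2(Y')$ is algebraic. More precisely, it is the image of an algebraic class on $S_t$ for some $t\in U(k)$.
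\end{prop}
\begin{proof}
Take $k_0$ so large that its Galois group fixes $\lambda$. Write $T=H_1(Y')$. Choose $w\in(T\otimes T)(-1)$ mapping to $\lambda$ under \eqref{H2}. Its skew part $w^-\in(T\otimes T)(-1)\otimes\Q_\ell$ is the unique skew tensor mapping to $\lambda$, so it is Galois invariant. If $\ell$ is odd, then $w^-$ is integral and we take $w=w^-$.

Consider the K\"unneth summand
\[
\Lambda=(H_1(C')\otimes H_1(C'))(-1)\subset H_2(C'\times C').
\]
On it $\tau$ acts by $a\otimes b\mapsto-b\otimes a$, and $m_*(a\otimes b)=\epsilon f'_*a\wedge f'_*b$. Put $x=(s\otimes s)w\in\Lambda$. We have
\begin{equation}\label{push}
m_*x=\epsilon\lambda,\qquad m_*M=0 .
\end{equation}
The first equation follows from $f'_*s={\rm id}$. The second holds because $G$ acts trivially on $T$, so that $f'_*P=0$.

Let $e\in\Q_\ell[\Gamma]$ be the averaging idempotent. For either parity of $\ell$, $ex$ is the $G$-average of the skew tensor $(s\otimes s)w^-$. There are no $G$-invariants in $V^G\otimes P$ or $P\otimes V^G$. Therefore
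\begin{equation}\label{ex}
ex=x_0+x_1,\qquad x_0=(\bar s\otimes\bar s)w^-,\quad x_1\in M .
\end{equation}
By Lemma \ref{lem:section}, $x_0$ is fixed by all of $\Pi$.

Now $M\cap\Lambda$ is an open subgroup of $M$. By Proposition \ref{prop:dense} there is $y\in M\cap\Lambda$ such that $x_1+y$ is fixed by a Frobenius element $F$. Since $ey=y$, the class
\[
e(x+y)=x_0+(x_1+y)
\]
is fixed by $F$.

The element $F$ comes from a point $t\in U(k)$ and a path in $U$. Transport along the path is compatible with the action of $\Gamma$ and with $m_*$. It carries $x+y$ to an integral class $z\in H_2(C'_t\times C'_t)$ such that $ez$ is a Tate class and, by \eqref{push}, $m_*z=\epsilon\lambda$. By Tate's theorem \cite{Ta}, a Tate class on a product of two curves is a $\Q_\ell$-linear combination of divisor classes. So the integral class
\[
\rho_*z=\rho_*(ez)\in H_2(S_t)
\]
becomes algebraic after multiplication by a power of $\ell$. By Lemma \ref{lem:sat} it is algebraic. Its image in $H_2(Y')$ is $\epsilon\lambda$.
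\end{proof}

\begin{rmk}\label{rmk:two}
Proposition \ref{prop:dense} applies only to skew tensors. For $\ell=2$ the integral skew tensors in $T\otimes T$ map onto $2\bigwedge^2T$. Dividing by $G$ alone would therefore give only $2\lambda$, which says nothing new for a Prym variety. Dividing by $\tau$ allows an arbitrary lift $w$. It forces us to use the sum map, and hence a group $G$ of exponent $2$. This is the reason for the induction in the next proof.
\end{rmk}

We write $A^\vee$ for the dual of an abelian variety $A$. The Weil pairing and the K\"unneth formula exhibit
\begin{equation}\label{kappa}
\End(H_1(A))=(H_1(A)\otimes H_1(A^\vee))(-1)
\end{equation}
as a direct summand of $H_2(A\times A^\vee)$. The identity defines a unimodular Tate class $\kappa_A$. Its role in the integral Hodge and Tate conjectures was brought out in \cite{BG}, \cite{V2} and \cite{SS}.

\begin{thm}\label{thm:tate}
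Let $A$ be an abelian variety of dimension $g\ge1$ over $\overline{\F}_p$, and let $\ell\neq p$ be a prime. Then every Tate class in $H^{2g-2}(A,\Z_\ell(g-1))$ lies in the image of $CH_1(A)\otimes\Z_\ell$.
\end{thm}
\begin{proof}
Say that a nonzero abelian variety $B$ is \emph{good} if $H_2(B\times B^\vee)$ contains an algebraic unimodular class. A Jacobian is good, since it is self-dual and the class of the curve in it is unimodular.

We claim that if $\alpha:B'\to B$ is an isogeny and $B$ is good, then $B'$ is good. Factoring $\alpha$, we may assume that $n=\deg\alpha$ is either prime to $\ell$ or equal to $\ell$. Let $\beta:B\to B'$ satisfy $\beta\alpha=n$. In the first case $\beta\times\alpha^\vee:B\times B^\vee\to B'\times B'^\vee$ is an isomorphism on $H_1$, and we push the given class forward. In the second case the kernel of
\[
\alpha\times\beta^\vee:B'\times B'^\vee\to B\times B^\vee
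\]
is nonzero and killed by $\ell$. Proposition \ref{prop:step} shows that $\kappa_{B'}$ is algebraic. This proves the claim.

The variety $A$ is a quotient of a Jacobian $J$. By Poincar\'e reducibility there is an isogeny $B=A\times A_1\to J$ for some $A_1$, so $B$ is good. Apply Proposition \ref{prop:step} to multiplication by $\ell$ on $Y=B\times B^\vee$. It shows that all Tate classes in $H_2(Y)$ are algebraic. The same follows for the direct factor $A$, by pushing forward along $A\to Y\to A$.
\end{proof}

We record two consequences. The deductions are those of \cite{V2}, \cite{SS} and of \cite{MP}, \cite{BG} respectively.

\begin{cor}\label{cor:summand}
For every abelian variety $A$ over $\overline{\F}_p$, multiplication by some power of $p$ factors through a product of Jacobians. If multiplication by some integer prime to $p$ also does, then $A$ is a direct summand of a product of Jacobians.
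\end{cor}
\begin{proof}
The endomorphisms which factor through a product of Jacobians form an ideal $\sI\subset\End(A)$. Let $(a,b):D\to A\times A^\vee$ be a morphism from a smooth connected projective curve. The component of its class in \eqref{kappa} is, up to sign, induced by
\[
A\xrightarrow{b^*}J(D)\xrightarrow{a_*}A ,
\]
which lies in $\sI$. The class $\kappa_A$ is algebraic, and $\End(A)\otimes\Z_\ell$ embeds in $\End(H_1(A))$. So $1\in\sI\otimes\Z_\ell$ for all $\ell\neq p$. The image of $1$ in the finitely generated group $\End(A)/\sI$ therefore has $p$-power order. Both assertions follow.
\end{proof}

\begin{cor}\label{cor:minimal}
Let $(A,\theta)$ be a principally polarized abelian variety of dimension $g$ over $\overline{\F}_p$. For all $j$ and all $\ell\neq p$, the class $\theta^j/j!\in H^{2j}(A,\Z_\ell(j))$ lies in the image of $CH^j(A)\otimes\Z_\ell$.
\end{cor}
\begin{proof}
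A computation in a symplectic basis shows that $\lambda=\theta^{g-1}/(g-1)!$ is integral, and that its Pontryagin powers satisfy $\lambda^{*i}/i!=\theta^{g-i}/(g-i)!$. By Theorem \ref{thm:tate}, $\lambda$ is algebraic. Approximating the coefficients by positive integers, we write $\lambda=[D]+i!\,\mu$. Here $\mu$ is algebraic and $D$ is a smooth curve, possibly disconnected, mapping to $A$. Then $\lambda^{*i}/i!$ differs by an algebraic class from $[D]^{*i}/i!$, which is the direct image of the class of $\Sym^iD$.
\end{proof}

For the failure of Corollary \ref{cor:minimal} on very general complex abelian varieties, see \cite{EGS} and \cite{ES}.

\section{Cubic threefolds}\label{sec:cubic}

Let $p$ be odd and let $X\subset\P^4$ be a smooth cubic threefold over an algebraically closed field of characteristic $p$. Projection from a general line makes the blow-up of $X$ along that line a conic bundle over $\P^2$. Its discriminant is a plane quintic $D$ with an \'etale double cover $\tilde D\to D$. The intermediate Jacobian $(J(X),\theta)$ is the Prym variety of this cover, a principally polarized abelian variety of dimension $5$. We use the following criterion, due to Voisin \cite{V1} in characteristic $0$.

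\begin{thm}[Mboro, {\cite[Theorems 1.1 and 1.3]{Mb}}]\label{thm:mboro}
The cubic $X$ has a decomposition of the diagonal \eqref{dec} if and only if $\theta^4/4!\in H^8(J(X),\Z_2(4))$ lies in the image of $CH_1(J(X))\otimes\Z_2$.
\end{thm}

\begin{thm}\label{thm:cubic}
Let $p$ be odd. Every smooth cubic threefold $X$ over $\overline{\F}_p$ has a decomposition of the diagonal. Equivalently, $\deg:CH_0(X_L)\to\Z$ is an isomorphism for every field $L\supset\overline{\F}_p$.
\end{thm}
\begin{proof}
The class $\theta^4/4!$ is integral, and it is a Tate class since $\theta$ is defined over a finite field. By Theorem \ref{thm:tate} with $\ell=2$ it is algebraic. Theorem \ref{thm:mboro} applies.
\end{proof}

\begin{ex}
For the cubic, one step of the induction suffices. Take $Y=J(\tilde D)$ and $Y'=J(X)\times J(D)$, with $\varphi$ given by inclusion and pullback. Applying the norm shows that $G=\ker\varphi$ is killed by $2$, and the class of $\tilde D$ in $Y$ is unimodular. By Proposition \ref{prop:step}, the minimal class of $J(X)$ comes from divisors on a single surface $S_t$. This surface is the \'etale cover $\Sym^2C_t\times_YY'$ of the symmetric square of a curve.
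\end{ex}

\begin{ex}
Let $\iota$ be an involution of a curve $\tilde D$ over $\overline{\F}_p$, and let $A=(1-\iota)J(\tilde D)$ be the Prym variety. The inclusion $A\to J(\tilde D)$ followed by $1-\iota$ is multiplication by $2$. By Corollary \ref{cor:summand}, for $p$ odd every Prym variety over $\overline{\F}_p$ is a direct summand of a product of Jacobians. This applies in particular to $J(X)$.

The same conclusion holds for every principally polarized abelian variety $A$ over $\overline{\F}_p$ of dimension $g\leq p$. Indeed, the image of the cycle $\theta^{g-1}$ under the graph of the polarization $A\to A^\vee$ shows that $(g-1)!\in\sI$, and this integer is prime to $p$.
\end{ex}

\begin{thebibliography}{99}

\bibitem{AK} A. Altman, S. Kleiman, Bertini theorems for hypersurface sections containing a subscheme, Comm. Algebra 7 (1979), 775--790.

\bibitem{BG} T. Beckmann, O. de Gaay Fortman, Integral Fourier transforms and the integral Hodge conjecture for one-cycles on abelian varieties, Compos. Math. 159 (2023), 1188--1213.

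\bibitem{CT} J.-L. Colliot-Th\'el\`ene, $CH_0$-trivialit\'e universelle d'hypersurfaces cubiques presque diagonales, Algebr. Geom. 4 (2017), 597--602.

\bibitem{De} P. Deligne, La conjecture de Weil. II, Publ. Math. IH\'ES 52 (1980), 137--252.

\bibitem{SGA} P. Deligne, N. Katz, Groupes de monodromie en g\'eom\'etrie alg\'ebrique (SGA 7 II), Lecture Notes in Math. 340, Springer, 1973.

\bibitem{EGS} P. Engel, O. de Gaay Fortman, S. Schreieder, Matroids and the integral Hodge conjecture for abelian varieties, arXiv:2507.15704.

\bibitem{ES} P. Engel, S. Schreieder, On the degree of subvarieties on abelian varieties, arXiv:2606.31894.

\bibitem{K1} N. Katz, Exponential sums and differential equations, Ann. of Math. Studies 124, Princeton University Press, 1990.

\bibitem{K2} N. Katz, Larsen's alternative, moments, and the monodromy of Lefschetz pencils, in: Contributions to automorphic forms, geometry, and number theory, Johns Hopkins University Press, 2004, 521--560.

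\bibitem{Mb} R. Mboro, On the universal $CH_0$ group of cubic threefolds in positive characteristic, Manuscripta Math. 154 (2017), 147--168; numbering as in arXiv:1602.06767.

\bibitem{MP} B. Moonen, A. Polishchuk, Divided powers in Chow rings and integral Fourier transforms, Adv. Math. 224 (2010), 2216--2236.

\bibitem{SS} F. Scavia, F. Suzuki, On direct summands of products of Jacobians over arbitrary fields, arXiv:2507.09821.

\bibitem{Sc} C. Schoen, An integral analog of the Tate conjecture for one-dimensional cycles on varieties over finite fields, Math. Ann. 311 (1998), 493--500.

\bibitem{Se} J.-P. Serre, Zeta and $L$ functions, in: Arithmetical algebraic geometry, Harper and Row, 1965, 82--92.

\bibitem{Ta} J. Tate, Endomorphisms of abelian varieties over finite fields, Invent. Math. 2 (1966), 134--144.

\bibitem{TX} Z. Tian, Z. Xu, Integral Tate conjecture for one-cycles and local-global principle for rationally connected varieties, arXiv:2612.03876.

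\bibitem{To} B. Totaro, The integral Hodge conjecture for 3-folds of Kodaira dimension zero, J. Inst. Math. Jussieu 20 (2021), 1697--1717.

\bibitem{V1} C. Voisin, On the universal $CH_0$ group of cubic hypersurfaces, J. Eur. Math. Soc. 19 (2017), 1619--1653.

\bibitem{V2} C. Voisin, Cycle classes on abelian varieties and the geometry of the Abel--Jacobi map, Pure Appl. Math. Q. 20 (2024).

\end{thebibliography}

\end{document}
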